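# Floer cohomology of complex Lagrangians is the cohomology of vanishing cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Brav, Bussi, Dupont, Joyce and Szendrői that the Floer cohomology of two complex Lagrangians is the hypercohomology of the perverse sheaf of vanishing cycles on their intersection. No condition is imposed on the singularities of the intersection. The local statement holds over $\mathbb Z$ and extends to non-compact intersections. It gives a symplectic Floer complex for the Abouzaid–Manolescu $SL(2,\mathbb C)$ invariant of every closed oriented 3-manifold. The method also gives a Morse complex for the sheaf of vanishing cycles of every regular function on a smooth quasi-projective variety.

## 1. Introduction

Let $(X,\Omega)$ be a complex symplectic manifold of complex dimension $2n$. Let $L_0,L_1\subset X$ be complex Lagrangian submanifolds, closed as subsets, with chosen square roots $K_{L_i}^{1/2}$ (equivalently, spin structures). The intersection $Z=L_0\cap L_1$ is locally the critical locus of a holomorphic function, and may be singular and non-reduced. The local sheaves of vanishing cycles glue to a perverse sheaf $P$ of $\mathbb Z$-modules on $Z$ [BBDJS, Bu].

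The $L_i$ are also Lagrangian for the real symplectic form $\omega=\operatorname{Re}\Omega$. They are canonically graded, because the complex Lagrangian Grassmannian is simply connected. The conjecture of [BBDJS, Remark 6.15] is that
$$HF^{k}(L_0,L_1)\cong \mathbb H^{k-n}(Z,P).$$
It follows earlier proposals of Kapustin [Ka] and Behrend–Fantechi [BF]. It underlies the definition of $SL(2,\mathbb C)$ Floer homology in [AM], and is a basic expectation of holomorphic Floer theory [DR, Appendix B; KoS].

### 1.1 Previous results

Floer [F2] and Poźniak [Poz] computed Floer cohomology for graphs of exact forms and local Floer cohomology for clean intersections. Solomon and Verbitsky [SV] proved that Floer theory of complex Lagrangians in a hyperkähler manifold is local, and computed it when the intersection is clean.

Gunningham and Safronov [GS] identified $P\otimes\mathbb C$ with a Hom complex of deformation quantization modules and, for conic Lagrangians, of microsheaves. In Weinstein settings, sheaves and microsheaves are related to Fukaya categories [J, GPS, CKNS]. As noted in [GS], this leaves open the comparison with Floer theory in a general $X$.

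For a regular function on a smooth variety, Doan and Muñoz-Echániz [DM] constructed a Morse complex that computes the hypercohomology of the sheaf of vanishing cycles when there are no bifurcations at infinity. They showed that it can give a different answer otherwise, and recorded the general problem as open.

### 1.2 New results

Let $H$ be a smooth function on $X$ whose restriction to $Z$ is proper and bounded below, and put $Z_H^c=Z\cap\{H\le c\}$. Consider the Floer complex of a small generic perturbation of $\epsilon H$. Keep the chords near $Z$ with action in $(\epsilon a,\epsilon b]$, and count the strips that stay close to constant paths. We show in §2 that this defines a group $HF^*_{\rm loc}(\epsilon H;a,b)$ for small $\epsilon$, with no assumption on $X$ at infinity. If $Z$ is compact, $H=0$ and $a<0<b$, this group is the usual local Floer cohomology $HF^*_{\rm loc}(L_0,L_1)$ [Poz].

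**Theorem A.** *The following hold with integer coefficients.*

1. *If $Z$ is compact, then $HF^k_{\rm loc}(L_0,L_1)\cong\mathbb H^{k-n}(Z,P)$.*
2. *Let $Z$ be arbitrary and let $H$ also be subanalytic. For $a<b$ outside a closed set of measure zero, and all sufficiently small $\epsilon$,*
$$HF^k_{\rm loc}(\epsilon H;a,b)\cong \mathbb H^{k-n}(Z^b_H,Z^a_H;P).$$
3. *Let $X,\Omega,L_0,L_1$ be algebraic and let $H$ be semialgebraic. For $a<\min_Z H$, all large $b$, and all sufficiently small $\epsilon$,*
$$HF^k_{\rm loc}(\epsilon H;a,b)\cong\mathbb H^{k-n}(Z,P).$$

Functions $H$ as in (3) exist on every smooth quasi-projective variety.

Let $\Lambda$ be the Novikov field over a field $\Bbbk$. Compact complex Lagrangians bound no non-constant holomorphic discs for suitable almost complex structures. As in [SV], we use such a structure to define their full Floer cohomology, with zero bounding cochains.

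**Theorem B.** *Let $L_0,L_1$ be compact. Let $X$ be compact, or geometrically bounded in the sense of §7. For every field $\Bbbk$,*
$$HF^k(L_0,L_1;\Lambda)\cong \mathbb H^{k-n}(Z,P\otimes^L\Bbbk)\otimes_\Bbbk\Lambda .$$

The next result solves the problem of [DM] for quasi-projective varieties. Here $\mathcal{PV}_w$ is the perverse sheaf of vanishing cycles of $w$, summed over all critical values.

**Theorem C.** *Let $w$ be a regular function on a smooth quasi-projective variety of dimension $n$, with critical locus $Z$. Fix a Riemannian metric and a smooth proper semialgebraic function $\rho\ge0$. Take $b$ large and then $\epsilon$ small. Form the Morse complex of a small generic perturbation of $\operatorname{Re}w+\epsilon\rho$, using the critical points in $\{\rho\le b\}$ and the gradient lines in a small neighbourhood of $Z^b_\rho$. Its $k$-th cohomology is $\mathbb H^{k-n}(Z,\mathcal{PV}_w)$.*

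These theorems have three immediate consequences.

* **Intersection bounds.** In Theorem B, if $\varphi$ is Hamiltonian and $\varphi(L_1)$ is transverse to $L_0$, then $\#(L_0\cap\varphi(L_1))\ge\dim\mathbb H^*(Z,P\otimes^L\Bbbk)$.
* **Deformation quantization.** For $\Bbbk=\mathbb C$, Theorem B and [GS, Theorem A] give $\dim_\Lambda HF^k(L_0,L_1)=\dim_{\mathbb C((\hbar))}\operatorname{Ext}^k(\mathsf M_{L_0},\mathsf M_{L_1})$, where $\mathsf M_{L_i}$ are the canonical deformation quantization modules.
* **$SL(2,\mathbb C)$ Floer homology.** The invariants $HP^*(Y)$ and $HP^*_\#(Y)$ of [AM] are the groups $\mathbb H^*(Z,P)$ for algebraic Lagrangians associated with a Heegaard splitting of $Y$. Abouzaid and Manolescu conjectured that a symplectic construction, if one could be given, would recover their invariant. Theorem A(3) gives such a construction.

Our isomorphisms are of graded groups. We do not treat products, monodromy, or the gauge-theoretic version of the last statement.

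### 1.3 Method and standard tools

In general $L_1$ is a graph over $L_0$ only locally, and Floer complexes do not obviously glue. We show that action windows of size $\epsilon$ turn Floer theory into a cohomology theory on compact pairs in $Z$ (§§2–3). On small pairs this theory agrees with cohomology with coefficients in $P$ (§§4–5). Perversity then forces global agreement, so no chain-level gluing is needed (§6).

The use of Łojasiewicz's inequality for the action, and of a generic angle in §7, comes from [SV]. Lemma 2.2(iii) is modelled on the no-crossing lemma of [DM]. Localizing Floer theory by limits over Hamiltonians follows [Vi, Va]. The cells in §6 are MacPherson's perverse cells [Pol, Vy].

We use the following standard results, and the defining properties of $P$ recalled in §5.

**(F)** Transversality, compactness, gluing and spin orientations for Floer strips in the absence of bubbling [F1, FHS, Se].

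**(M)** Let $(Y,Y^-)$ be a compact regular index pair for a Morse–Smale gradient flow. The Morse complex of the critical points and flow lines in $Y\setminus Y^-$ computes $H^*(Y,Y^-)$, compatibly with the exact sequences of sublevel sets. If a time-dependent gradient flow maps one such pair to another, the map it induces is the continuation map [Sa, RV].

**(S)** Let $f$ be real analytic. Near a zero of $f$, Łojasiewicz's inequality $|f|\le C|df|^{1+\nu}$ holds for some $0<\nu\le1$. The critical set of $f$ has a locally finite stratification whose tangent spaces are annihilated by all limits of $df/|df|$ (Thom's $a_f$ condition) [KP]. Finite families of compact subanalytic sets have compatible subanalytic triangulations [Ha].

## 2. Small strips

In §§2–4, $(M,\omega)$ is a real analytic symplectic manifold of dimension $2m$ with an auxiliary metric. The Lagrangians $L_0,L_1$ are real analytic, closed as subsets, oriented and spin, and $Z=L_0\cap L_1$. We fix a *grading*: a homotopy class of paths of Lagrangian planes from $T_zL_0$ to $T_zL_1$, continuous in $z\in Z$.

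Our conventions are $\omega=\sum dp_j\wedge dq_j$ on $T^*\mathbb R^m$ and $\omega(X_G,\cdot)=-dG$. A *path* is a smooth map $\gamma:[0,1]\to M$ with $\gamma(i)\in L_i$. It is a *chord* of $G=G_t$ if $\dot\gamma=X_G$. A *strip* is a solution of
$$\partial_su+J(\partial_tu-X_G)=0,\qquad u(s,i)\in L_i, \tag{2.1}$$
which converges to chords at both ends. Here $J$ is $\omega$-tame, and $G,J$ may depend on $(s,t)$. Differentials and continuation maps send $u(+\infty)$ to $u(-\infty)$.

Let $K\subset Z$ be compact. A path is *$(K,\eta)$-small* if it lies in the open $\eta$-ball about some point of $K$. A strip is small if every path $u(s)=u(s,\cdot)$ is small. A small strip can still travel far along $Z$.

**Lemma 2.1.** *For some $\eta,\nu,C>0$ there is a function $\mathcal A$ on $(K,\eta)$-small paths with*
$$d\mathcal A_\gamma(\xi)=\int_0^1\omega(\dot\gamma,\xi)\,dt,\qquad |\mathcal A(\gamma)|\le C\|\dot\gamma\|_{L^2}^{1+\nu}.$$

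*Proof.* Near a point of $Z$ choose analytic Darboux coordinates with $L_0=\{p=0\}$ and $L_1=\{p=df(q)\}$, where $f$ vanishes at the point. After shrinking, $|f|\le C|df|^{1+\nu}$, so $f=0$ on $Z$. Put
$$\mathcal A(\gamma)=f(q(1))-\int_\gamma p\,dq. \tag{2.2}$$
This has the stated differential. Since $p(0)=0$, we have $|p(t)|\le C\min(1,\operatorname{length}\gamma)$. Since $df(q(1))=p(1)$, the estimate follows.

Two such local functions have the same differential and vanish on constant paths. They therefore agree near the constant paths in their overlap. Cover $K$ by finitely many charts and take $\eta$ small. ∎

The *action* is $\mathcal A_G(\gamma)=\mathcal A(\gamma)+\int_0^1G_t(\gamma(t))\,dt$. Along a small strip,
$$\frac d{ds}\mathcal A_{G_s}(u(s))=-\int_0^1\omega(\partial_su,J\partial_su)\,dt+\int_0^1(\partial_sG)(u)\,dt. \tag{2.3}$$

A *datum* $D=(H,a,b)$ consists of numbers $a<b$ and a smooth function $H$ that is proper and bounded below on $Z$. It also includes $t$-dependent pairs $(G^\epsilon,J^\epsilon)$ for small $\epsilon>0$. We require that $G^\epsilon/\epsilon\to H$ and that $J^\epsilon$ has a tame limit, both in $C^\infty_{\rm loc}$. We often omit the superscript $\epsilon$.

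A *homotopy* is a smooth family of data $D_s$, constant for large $|s|$. We require the same convergence with $s$ as an additional variable, and that all the sets $Z_{H_s}^{b_s+1}$ lie in one compact set $K\subset Z$. A homotopy is *admissible* if there is $\delta>0$ such that, for $c\in\{a,b\}$ and small $\epsilon$,
$$\partial_s(G_s^\epsilon-\epsilon c_s)\le0\quad\text{within distance $\delta$ of } Z\cap\{|H_s-c_s|\le\delta\}. \tag{2.4}$$
Constant homotopies are admissible.

**Lemma 2.2 (confinement).** *Fix an admissible homotopy and a small $\eta$. As $\epsilon\to0$, the following hold uniformly in $s$ and in the $(K,\eta)$-small strip $u$.*

*(i) $|\mathcal A(u(s))|\le C\epsilon^{1+\nu}$.*

*(ii) The path $u(s)$ is within distance $o(1)$ of a point $z(s)\in Z$, and $\epsilon^{-1}\mathcal A_{G_s}(u(s))=H_s(z(s))+o(1)$.*

*(iii) Let $c\in\{a,b\}$. If $\mathcal A_{G_s}(u(s))\le\epsilon c_s$ at $s=-\infty$, then this holds for all $s$, and $u$ is $(K,\eta/2)$-small.*

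*Proof.* Since $X_G=O(\epsilon)$, equation (2.1) gives, for some $c_0>0$,
$$\frac d{ds}\mathcal A(u(s))=\int_0^1\omega(\partial_tu,-J\partial_tu+JX_G)\,dt\le-c_0\|\partial_tu\|_{L^2}^2+C\epsilon^2. \tag{2.5}$$
By Lemma 2.1, for large $C_1$ the right side is negative whenever $|\mathcal A(u(s))|>C_1\epsilon^{1+\nu}$. Chords satisfy $|\mathcal A|\le C_1\epsilon^{1+\nu}$. A value above $C_1\epsilon^{1+\nu}$ would contradict the limit at $-\infty$, and a value below $-C_1\epsilon^{1+\nu}$ would contradict the limit at $+\infty$. This proves (i).

Integrating (2.5) and using (i) and (2.1) gives
$$\int_{[s-1,s+1]\times[0,1]}|du|^2=O(\epsilon^{1+\nu}).$$
So no bubbling occurs. By elliptic compactness, any sequence of paths $u(s)$ with $\epsilon\to0$ has a subsequence converging to a constant path, which lies in $Z$. Together with (i), this proves (ii).

Put $y(s)=\epsilon^{-1}\mathcal A_{G_s}(u(s))-c_s$. By (ii), (2.3) and (2.4), we have $y'\le0$ whenever $|y|\le\delta/2$. So $y(-\infty)\le0$ implies $y\le0$ everywhere. Then $H_s(z(s))\le b_s+o(1)$, so $z(s)\in K$. This proves (iii). ∎

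The estimates are uniform in compact families of homotopies. They do not depend on the lengths of the intervals on which a homotopy is constant.

By (iii), small strips starting at action at most $\epsilon b$ remain small under both limits and gluing. So (F) applies to them. From now on data are chosen generically. Then the small chords of action at most $\epsilon b$ are non-degenerate, none has action $\epsilon a$ or $\epsilon b$, and the small strips between them are regular.

The small chords with action in $(\epsilon a,\epsilon b]$ generate a finite cochain complex $CF(D)$ over $\mathbb Z$. For small $\epsilon$ it does not depend on $K$ or $\eta$. Its cohomology $HF(D)$ is the group $HF_{\rm loc}(\epsilon H;a,b)$ of the introduction.

Write $D\prec D'$ if
$$Z_H^a\subset\{H'<a'\}\quad\text{and}\quad Z_H^b\subset\{H'<b'\}.$$
No inequality between $H$ and $H'$ is required.

**Lemma 2.3.** *For $D\prec D'$ there is a continuation map $HF(D')\to HF(D)$, defined for small $\epsilon$. These maps are compatible with composition.*

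*Proof.* Let $\beta(s)$ increase from $0$ to $1$. Interpolate $H,G,a,b$ linearly with weight $\beta(s)$, and interpolate $J$ arbitrarily. Put $g=H-c$ and $g'=H'-c'$.

On $Z$, $g\le0$ implies $g'<0$. Hence $g'<g$ on the compact set of $(r,z)\in[0,1]\times Z$ where $(1-r)g+rg'=0$. Since
$$\partial_s(G_s-\epsilon c_s)=\epsilon\beta'(s)\,(g'-g+o(1)),$$
the homotopy is admissible. It stays admissible under small perturbations compactly supported where $\beta'>0$, and these suffice for transversality. By Lemma 2.2(iii), counting small strips gives a chain map $CF(D')\to CF(D)$. It is independent of the choices up to homotopy.

Let $D_0\prec D_1\prec D_2$, and put $D^r=(1-r)D_0+rD_1$. Each sublevel set of $D^r$ lies in the union of the corresponding sets of $D_0$ and $D_1$, so $D^r\prec D_2$. Follow the segment from $D_0$ to $D^r$ and then the segment from $D^r$ to $D_2$. As $r$ varies in $[0,1]$, this is a family of admissible homotopies joining the direct homotopy to the concatenation. The usual gluing and homotopy argument gives the composition law. ∎

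If $D$ and $D'$ have the same $G$ and $J$, the continuation map is the obvious map changing the action window.

## 3. A cohomology theory on $Z$

Each construction above works for $\epsilon$ below a threshold that depends on the data. The following formalism keeps track of this.

Let $\mathcal G$ be the abelian category of families $(E_\epsilon)_{0<\epsilon<\epsilon_0}$ of graded abelian groups in a fixed universe. Its morphisms are germs at $\epsilon=0$ of families of homomorphisms. We regard groups as constant families.

The category $\operatorname{Ind}\mathcal G$ of formal directed colimits is abelian, and its directed colimits are exact. The embedding $\mathcal G\to\operatorname{Ind}\mathcal G$ is exact and fully faithful [KS2, §8.6]. We write $\operatorname{indlim}$ for colimits in $\operatorname{Ind}\mathcal G$. By full faithfulness, an isomorphism in $\operatorname{Ind}\mathcal G$ between two families gives isomorphisms of groups for all small $\epsilon$.

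Let $B\subset A\subset Z$ be compact. A datum is *adapted* to $(A,B)$ if $H<b$ on $A$ and $H<a$ on $B$. There are adapted data with $Z_H^b$ and $Z_H^a$ in any given neighbourhoods of $A$ and $B$. So adapted data are directed downwards by $\prec$. Define
$$\mathcal H^*(A,B)=\operatorname*{indlim}_{D\text{ adapted}}HF^*(D).$$
Data adapted to a pair are adapted to any smaller pair, so inclusions of pairs induce restriction maps.

To prove excision we need a notion of regular level. Let $\mathfrak C\subset T^*L_0|_Z$ be the Whitney normal cone of $L_1$ along $L_0$ [KS1, §4.1], where $\omega$ identifies the normal bundle of $L_0$ with $T^*L_0$. In the coordinates of Lemma 2.1, it is the closed cone of limits of $(q_j,t_j\,df(q_j))$ with $t_j>0$ and $q_j$ tending to a point of $Z$. Put
$$\Sigma(H)=\{z\in Z:-d(H|_{L_0})_z\in\mathfrak C\}.$$
Call $c$ a *regular level* of $H$ if $c\notin H(\Sigma(H))$.

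**Lemma 3.1.** *For every smooth $H$, the set $H(\Sigma(H))$ has measure zero. It is closed if $H|_Z$ is proper. If chords of $G^\epsilon$ converge to $z$ as $\epsilon\to0$, then $z\in\Sigma(H)$, and their actions divided by $\epsilon$ converge to $H(z)$.*

*Proof.* By the $a_f$ condition, each point of $\Sigma(H)$ is a critical point of $H$ on its stratum. So Sard's theorem applies. The set $\Sigma(H)$ is closed, which gives the second claim. A chord satisfies $\dot p=-\partial_qG$, so
$$df(q(1))=p(1)=-\epsilon(\partial_qH(z)+o(1)).$$
Hence $z\in\Sigma(H)$. The statement about actions follows from Lemma 2.1. ∎

**Proposition 3.2.**

*(a) Compact triples have natural long exact sequences in $\mathcal H^*$.*

*(b) If $(A',B')\subset(A,B)$ and $A'\setminus B'=A\setminus B$, then $\mathcal H^*(A,B)\to\mathcal H^*(A',B')$ is an isomorphism.*

*(c) If $D=(H,a,b)$ and $a,b$ are regular levels, then $\mathcal H^*(Z^b_H,Z^a_H)\cong HF^*(D)$.*

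*Proof.* (a) Use data with three levels $a<b<c$, adapted to the three sets. They give exact sequences
$$0\to CF(H,b,c)\to CF(H,a,c)\to CF(H,a,b)\to0,$$
which continuation maps respect. These data are cofinal for each of the three pairs. Pass to the colimit.

(c) The data $(H,a+\sigma,b+\sigma)$ with $\sigma\downarrow0$ are cofinal for $(Z_H^b,Z_H^a)$. By Lemma 3.1, for small $\sigma$ their complexes all equal $CF(D)$, and the transition maps are identities.

(b) The hypothesis says that $A=A'\cup B$ and $B'=A'\cap B$. Take relatively compact open neighbourhoods $U,V,U',V'$ of $A,B,A',B'$ in $M$, with $U'\cup V\subset U$ and $V'\subset U'\cap V$. It suffices to find data $D'\prec D$, adapted to the two pairs and with sublevel sets in these neighbourhoods, whose continuation map is an isomorphism.

Choose smooth functions $\phi_1,\phi_2,\phi_3\ge0$ as follows:

* $\phi_1$ is proper, with zero set $A'$;
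* $\phi_2$ is supported in $V'$ and positive on $B'$;
* $\phi_3$ is compactly supported in $V\setminus A'$, and $2\phi_1-\phi_2-\phi_3<0$ on $B$.

The last choice is possible because $B\cap\{2\phi_1\ge\phi_2\}$ is compact and disjoint from $A'$. For $\lambda\in(1,2)$ put
$$H'=\lambda\phi_1-\phi_2,\qquad H=H'-\phi_3.$$
Then $H\le0$ on $A$, $H<0$ on $B$, $H>0$ outside $U$, and $H\ge0$ outside $V$. The same holds with primes. So all sufficiently narrow windows around $0$ give adapted data with sublevel sets in the required neighbourhoods.

By Lemma 3.1, choose $-\lambda$ to be a regular level of both $-\phi_2/\phi_1$ and $-(\phi_2+\phi_3)/\phi_1$ on $M\setminus A'$. At a zero of $H'$ outside $A'$ we have $dH'=\phi_1\,d(-\phi_2/\phi_1)$, and similarly for $H$. By compactness there is $\delta>0$ such that $\operatorname{supp}\phi_3$ misses both
$$\Sigma(H)\cap\{|H|\le\delta\}\quad\text{and}\quad\Sigma(H')\cap\{|H'|\le\delta\}.$$

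Shrink $\delta$ as needed. Choose $-\delta<a'<a<0<b'<b<\delta$ such that $[a',a]$ and $[b',b]$ consist of regular levels of both functions. Let $D=(H,a,b)$ and $D'=(H',a',b')$, with $G'=G+\epsilon\phi_3$ and $J'=J$. Then $D'\prec D$.

By Lemma 3.1, the two complexes have the same generators with the same actions, all lying outside $\operatorname{supp}\phi_3$. The linear homotopy from $G'$ to $G$ has $\partial_sG\le0$. By (2.3), every strip between generators strictly lowers the action unless it is stationary. The stationary strips are regular, since near them the equation does not depend on $s$. So the continuation matrix is triangular with unit diagonal. This persists under a sufficiently small generic perturbation, and the map is an isomorphism. ∎

## 4. Computation in a chart

### 4.1 Morse complexes and sheaves

Let $N$ be a Riemannian manifold with a rank one local system $\ell$. Let $f$ be a smooth function satisfying an inequality $|f|\le C|df|^{1+\nu}$ on each compact set. In this subsection $Z=\operatorname{Crit}f$. Write $U_{<c}=U\cap\{f<c\}$, and similarly $U_{\le c}$. Define
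$$\Phi_f=(R\Gamma_{\{f\ge0\}}\mathbb Z_N)|_Z .$$
For a compact pair $(A,B)$ in $Z$,
$$\mathbb H^*(A,B;\Phi_f\otimes\ell)=\varinjlim H^*(U,V\cup U_{<0};\ell), \tag{4.1}$$
where $(U,V)$ runs over relatively compact open neighbourhoods of $(A,B)$ in $N$. Below we omit the coefficients $\ell$.

A *Morse datum* $\mathsf D=(h,a,b)$ consists of levels $a<b$ and a smooth function $h$, proper and bounded below on $N$. It also includes generic functions $h^\epsilon\to h$, converging uniformly and in $C^\infty_{\rm loc}$. Adaptedness and $\prec$ are defined as before, with sublevel sets now taken in $N$. Put
$$F=f+\epsilon h^\epsilon,\qquad \tau=\epsilon/|\log\epsilon|,\qquad S=\{|f|\le2\tau\},\qquad Y^c=S\cap\{F\le\epsilon c\}.$$

On $S$ we have $F/\epsilon=h+o(1)$, so $Y^b$ lies in a fixed compact set. On $Y^b\cap\{|f|\ge\tau\}$ we have $|\nabla f|\gg\epsilon$, so the flow of $-\nabla F$ strictly decreases $f$ there. Hence $(Y^b,\,Y^a\cup Y^b_{\le-2\tau})$ is a regular index pair. Let $HM(\mathsf D)$ be its Morse cohomology. By (M), after thickening the exit set along the flow,
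$$HM^*(\mathsf D)\cong H^*(Y^b,\,Y^a\cup Y^b_{<-\tau}). \tag{4.2}$$

Suppose $\mathsf D\prec\mathsf D'$. The computation in Lemma 2.3 shows that the sets $Y_s^c$ increase along the linear homotopy. The time-dependent flow, stopped at $f=-2\tau$, therefore gives a map of pairs homotopic to the inclusion. So under (4.2), continuation maps are restriction maps.

We will also use the following observation. Along any gradient or continuation line in a fixed compact set,
$$\tfrac d{ds}f\le-\tfrac12|\nabla f|^2+C\epsilon^2.$$
For lines connecting critical points, the proof of Lemma 2.2(i) and (ii) then gives, uniformly,
$$f=O(\epsilon^{1+\nu}),\qquad \operatorname{dist}(\cdot,Z)=o(1). \tag{4.3}$$

**Lemma 4.1.** *There is a morphism*
$$\operatorname*{indlim}_{\mathsf D\text{ adapted}}HM^*(\mathsf D)\to\mathbb H^*(A,B;\Phi_f\otimes\ell)$$
*commuting with restriction and connecting maps. It is an isomorphism if $f$ is analytic and $A,B$ are subanalytic.*

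*Proof.* Since $F/\epsilon=h+o(1)$ on $S$, the pairs $(Y^b,Y^a)$ and $(U\cap S,V\cap S)$ are mutually cofinal as germs in $\epsilon$. By (4.2) and excision,
$$\operatorname{indlim}HM^*(\mathsf D)\cong\operatorname{indlim}H^*(U_{\le2\tau},\,V_{\le2\tau}\cup U_{<-\tau}).$$
We claim that restriction from $\operatorname{indlim}H^*(U,V\cup U_{<0})$ to the right side is an isomorphism. By exact sequences it suffices to treat $B=V=\emptyset$, and to show that
$$\operatorname{indlim}H^*(U,U_{\le2\tau})=0=\operatorname{indlim}H^*(U_{<0},U_{<-\tau}).$$

Put $\mu=\nu/(1+\nu)$. A gradient line of $f$ in $U$ between levels $t_1,t_2$ of the same sign has length at most $C\big||t_1|^\mu-|t_2|^\mu\big|$. Also $f=0$ on $A$. So there is a smaller neighbourhood $U'$ of $A$, independent of $\epsilon$, for which the following two deformations stay inside $U$:

* push the points of $U'$ down the gradient of $f$ until $f\le2\tau$;
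* push the points of $U'_{<0}$ down until $f\le-2\tau$.

These show that both restriction maps from $U$ to $U'$ vanish, which proves the claim.

Now map the formal colimit of the groups $H^*(U,V\cup U_{<0})$ to their actual colimit (4.1). In the analytic case $R\Gamma_{\{f\ge0\}}\ell$ is constructible. The system is then constant along shrinking regular neighbourhoods in a compatible triangulation, so this map is an isomorphism. Every step respects restriction and connecting maps. ∎

### 4.2 Floer complexes and Morse complexes

A *chart* is an open symplectic embedding $\psi:W\to T^*N$, with $W\subset M$ and $N\subset\mathbb R^m$ open, such that:

* $L_0\cap W$ maps onto the zero section and $L_1\cap W$ onto the graph of $df$;
* $f$ is smooth, vanishes on its critical set, and has $\|\operatorname{Hess}f\|<1$;
* the projection $L_1\cap W\to L_0\cap W$ preserves orientations, and the graphs of $t\operatorname{Hess}f$, $t\in[0,1]$, represent the grading.

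Charts need not be analytic. Formula (2.2) holds in any chart, and the path $t\mapsto(q,t\,df(q))$ has $\mathcal A=f(q)$. So Lemma 2.1 gives the inequality assumed in §4.1.

The two spin structures project to $N$, and the isomorphisms between them form a double cover. Let $\ell_\psi$ be the associated local system.

**Proposition 4.2.** *For compact pairs in $Z\cap W$ there are morphisms*
$$\alpha_\psi:\mathcal H^*(A,B)\to\mathbb H^*(A,B;\Phi_f\otimes\ell_\psi).$$
*They commute with restriction and connecting maps, and depend only on the germ of $\psi$ along $A$. They are isomorphisms if $\psi$ is analytic and $A,B$ are subanalytic.*

*Proof.* Fix an open set $N_0\Subset N$ containing $A$, and use Morse data for the Euclidean metric with $\{h\le b\}\subset N_0$. Extend each to a Floer datum with $H>b$ on $Z\setminus N_0$. Near $Z\cap\overline{N_0}$ take $G=\epsilon h^\epsilon(q)$, and let $J_t$ be the pullback of the standard structure under $(q,p)\mapsto(q,p-t\,df(q))$. These Floer data are cofinal. By Lemma 2.2, all relevant strips, including continuation strips, lie where these formulas hold.

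We follow Floer's argument [F2]. After replacing $p$ by $p-t\,df(q)$, equation (2.1) becomes
$$\partial_sq+\partial_tp+\nabla F_s(q)=0,\qquad\partial_sp-\partial_tq=0,\qquad p(s,0)=p(s,1)=0,$$
with $\|\operatorname{Hess}F_s\|\le2$. Thus $(\partial_s^2+\partial_t^2)p=-(\operatorname{Hess}F_s)\partial_sp$. The function $e(s)=\int_0^1|p|^2dt$ satisfies
$$\tfrac12e''=\int_0^1\Big(|\partial_sp|^2+|\partial_tp|^2-\langle p,(\operatorname{Hess}F_s)\partial_sp\rangle\Big)dt\ge(\pi^2-1)e .$$
It is bounded, so it vanishes. Hence $q$ is independent of $t$ and solves $\partial_sq=-\nabla F_s(q)$. By Lemma 2.2 and (4.3), the strips being counted are exactly the lines counted in §4.1.

Expand the $q$-component of the linearized equation in $\cos j\pi t$ and the $p$-component in $\sin j\pi t$. The part with $j=0$ is the linearized gradient equation. On the remaining modes the operator is invertible, because $\|\operatorname{Hess}F_s\|<\pi$. So regularity, indices and determinant lines agree with those of Morse theory, compatibly with gluing.

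The orientation line of a chord is defined using a path of Lagrangian planes carrying a spin structure that interpolates between the two given ones [Se, §§11–12]. In the chart, such an interpolation is a point of the double cover defining $\ell_\psi$. So the Floer orientation line is the Morse orientation line tensored with $\ell_\psi$. This identification uses only the germ of the chart at the chord.

The Floer complexes and continuation maps therefore equal the Morse ones with coefficients in $\ell_\psi$. Apply Lemma 4.1. Shrinking $N_0$ passes to a cofinal system, which proves the statement about germs. ∎

## 5. Change of chart

Return to $(X,\Omega)$ and $\omega=\operatorname{Re}\Omega$. A *holomorphic chart* is a system of holomorphic Darboux coordinates in which $L_0=\{p=0\}$ and $L_1=\{p=\partial w(q)\}$. Here $w$ is holomorphic on $N\subset\mathbb C^n$ and vanishes on $Z$. We also require $\|\operatorname{Hess}f\|<1$ for $f=\operatorname{Re}w$, which can be arranged by the rescaling $(q,p)\mapsto(cq,p/c)$. Such charts cover $Z$, and they are analytic charts in the sense of §4.2.

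There is an isomorphism $\mathcal{PV}_w\cong\Phi_f[n]$, natural under biholomorphisms [KS1, Exercise VIII.13; Sch, §1.3]. Along $Z$, the double cover defining $\ell_\psi$ consists of the isomorphisms $K_{L_0}^{1/2}\otimes K_{L_1}^{1/2}\to K_N$ whose square is the isomorphism $K_{L_0}\otimes K_{L_1}\to K_N^{2}$ given by projection to $N$.

The sheaf $P$ has the following properties. They are [BBDJS, Theorem 6.9], for charts of equal dimension, applied to the oriented d-critical structure on $Z$ constructed in [Bu].

**(P1)** Each holomorphic chart determines an isomorphism $\iota_\psi:P[-n]|_{Z\cap W}\to\Phi_f\otimes\ell_\psi$.

**(P2)** Let $\psi,\psi'$ be holomorphic charts. Let $\chi:N\to N'$ be an open holomorphic embedding with $w'\circ\chi=w$ that induces the identity of the complex space $Z$. Then $\iota_{\psi'}\iota_\psi^{-1}=\chi_*\otimes\lambda_\chi$, where $\lambda_\chi:\ell_\psi\to\ell_{\psi'}$ is induced by $\det d\chi$.

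**Lemma 5.1.** *Near $z\in Z$, any two holomorphic charts are joined by a smooth path $\psi_r$ of holomorphic charts. There are local biholomorphisms $\chi_r$, smooth in $r$, with $\chi_0=\mathrm{id}$ and $w_r\circ\chi_r=w_0$, such that*
$$\iota_{\psi_r}\iota_{\psi_0}^{-1}=\chi_{r*}\otimes(\text{parallel transport from }\ell_{\psi_0}\text{ to }\ell_{\psi_r}).$$

*Proof.* After translations in $q$, both charts send $z$ to $0$. They then differ by a symplectic germ $g$ preserving $\{p=0\}$. The germs $g(rx)/r$ join $g$ to its linear part, and all have the same linear part.

Whether $L_1$ is a graph near $z$ depends only on the linear part. The linear symplectic maps preserving $\{p=0\}$ form a connected complex group. The graph condition defines a non-empty Zariski open subset of it, which is connected. This gives a path. To keep the Hessian bound, rescale by a large $c$ before following the path, and scale back afterwards.

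The path is generated by holomorphic Hamiltonians $\kappa_r(q,p)$, which we normalize to vanish on $\{p=0\}$. Write $\kappa_r=p\cdot v_r(q,p)$. The functions $w_r$ satisfy the Hamilton–Jacobi equation
$$\partial_rw_r+\kappa_r(q,\partial w_r)=0. \tag{5.1}$$
There is no constant of integration, since both terms vanish on $Z$.

Let $\chi_r$ be the flow of $v_r(q,\partial w_r(q))$. By (5.1), $w_r\circ\chi_r=w_0$. Modulo the ideal $(\partial w_r)$ of $Z$, this vector field equals $v_r(q,0)$, which generates $\psi_r\psi_0^{-1}$ on the zero section. So $\chi_r$ induces the identity of the complex space $Z$, and (P2) applies. Finally, $\lambda_{\chi_r}$ is continuous in $r$ and is the identity at $r=0$. It is therefore parallel transport. ∎

To compare two charts, we turn a path between them into a single chart in a larger manifold. Let $\widetilde{\mathcal H}$ be the theory of §3 for $X\times T^*\mathbb R$ and the Lagrangians $L_i\times\mathbb R$, which meet in $Z\times\mathbb R$. Put
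$$\mathcal K^*(A,B)=\widetilde{\mathcal H}^*(A\times\{0\},B\times\{0\}).$$
This theory on $Z$ has exact sequences and excision by Proposition 3.2.

**Lemma 5.2.** *If $D=(H,a,b)$ and $a,b$ are regular levels, then $\mathcal K^*(Z_H^b,Z_H^a)\cong HF^*(D)$.*

*Proof.* Let $r$ be the coordinate on $\mathbb R$. The product data $(H+j^2r^2,\,a+1/j,\,b+1/j)$ are cofinal as $j\to\infty$. By the computation in Proposition 4.2, the only chord and the only strip in the factor $T^*\mathbb R$ are zero. They are regular, and the chord has degree $0$. The same holds for continuation strips. So for large $j$ all the complexes equal $CF(D)$, and the transition maps are identities. ∎

For a holomorphic chart $\psi$, the product $\tilde\psi=\psi\times\mathrm{id}$ is an analytic chart. On compact subanalytic pairs in $Z\cap W$, Proposition 4.2 and (P1) give isomorphisms
$$\beta_\psi=\iota_\psi^{-1}\alpha_{\tilde\psi}:\mathcal K^*(A,B)\to\mathbb H^{*-n}(A,B;P).$$

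**Proposition 5.3.** *Let $\psi,\psi'$ be holomorphic charts around $z$. Then $\beta_\psi=\beta_{\psi'}$ on all compact subanalytic pairs in some neighbourhood of $z$.*

*Proof.* Reparametrize the path of Lemma 5.1 so that $\psi_r=\psi$ for $r\le1-R$ and $\psi_r=\psi'$ for $r\ge-1$. With $\varrho$ the momentum dual to $r$, define
$$\Psi(x,r,\varrho)=\big(\psi_r(x),\,r,\,\varrho-\operatorname{Re}\kappa_r(\psi_r(x))\big).$$
This map is symplectic and takes $L_0\times\mathbb R$ to the zero section. By (5.1), it takes $L_1\times\mathbb R$ to the graph of $d\tilde f$, where $\tilde f(q,r)=\operatorname{Re}w_r(q)$. If the path is traversed slowly, then $\|\operatorname{Hess}\tilde f\|<1$. The orientation and grading conditions hold by continuity in $r$. So $\Psi$ is a chart. It equals $\tilde\psi$ near $r=-R$ and $\tilde\psi'$ near $r=0$.

The maps $\chi_r$ and parallel transport identify $\Phi_{\tilde f}\otimes\ell_\Psi$ with the pullback of $P[-n]$ to $Z\times\mathbb R$. By Lemma 5.1, on the slice at $r$ this identification is $\iota_{\psi_r}^{-1}$. So for each $T\in\{\{-R\},[-R,0],\{0\}\}$ we have two maps
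$$\alpha_\Psi,\ \alpha_{\tilde\psi}:\ \widetilde{\mathcal H}^*(A\times T,B\times T)\to\mathbb H^{*-n}(A,B;P),$$
both compatible with restriction in $T$.

They agree for $T=\{-R\}$, where the two charts have the same germ. Hence they agree for $T=[-R,0]$. The map $\alpha_{\tilde\psi}$ is an isomorphism for all three $T$, so restriction from $[-R,0]$ to $\{0\}$ is an isomorphism on $\widetilde{\mathcal H}^*$. Hence the two maps also agree for $T=\{0\}$. There they are $\beta_{\psi'}$ and $\beta_\psi$. ∎

## 6. From local to global

Fix a complex Whitney stratification of $Z$ for which $P$ is constructible. Let $H$ be as in Theorem A(2). Let $a<b$ be regular levels of $H$ which are also regular values of $H$ on every stratum. This excludes a closed set of measure zero. Put $A=Z_H^b$ and $B=Z_H^a$.

Cover $A$ by the interiors of finitely many compact sets $C_i$, each contained in a holomorphic chart $\psi_i$. By Proposition 5.3, each $z\in A$ has a neighbourhood with three properties: it lies in some $C_i$, it meets only those $C_i$ that contain $z$, and the corresponding maps $\beta_{\psi_i}$ agree in it. By the Lebesgue number lemma, there is $d_0>0$ and a well-defined isomorphism
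$$\beta:\mathcal K^*(S,T)\to\mathbb H^{*-n}(S,T;P) \tag{6.1}$$
for all compact subanalytic pairs in $A$ with $\operatorname{diam}S<d_0$. It commutes with restriction and connecting maps.

Triangulate $A$ subanalytically, compatibly with $B$ and the strata, so that closed stars have diameter less than $d_0$. Pass to the barycentric subdivision. Give the barycentre of a simplex of dimension $2j$ the *weight* $j$, and that of a simplex of dimension $2j-1$ the weight $-j$.

The vertices of any simplex $\sigma$ of the subdivision have distinct weights. If the interior of $\sigma$ lies in an original open simplex of dimension $e$, these weights lie in $[-\lceil e/2\rceil,\lfloor e/2\rfloor]$. Let $A_k$ be the full subcomplex on the vertices of weight at most $k$.

**Lemma 6.1.** *$\mathbb H^j(A_k\cup B,A_{k-1}\cup B;P)=0$ for $j\ne k$.*

*Proof.* Let $P'$ be the extension by zero of $P|_{A\setminus B}$ to $A$. The group in question is $\mathbb H^j(A_k,A_{k-1};P')$. We claim that at a point $x$ of an original open $e$-simplex,
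$$i_x^*P'\text{ lies in degrees }\le-\lceil e/2\rceil,\qquad i_x^!P'\text{ lies in degrees }\ge\lceil e/2\rceil. \tag{6.2}$$
For $P$ on $Z$, these are the support and cosupport conditions of a perverse sheaf. The first passes to $P'$ immediately.

For the second, only the levels $H=a$ and $H=b$ need attention. Near them, Thom's isotopy lemma makes $(Z,P)$ a product with an interval. At $0\in\mathbb R$, the costalk of $\mathbb Z_{(-\infty,0]}$ vanishes, and the costalk of $\mathbb Z_{(0,\infty)}$ equals that of $\mathbb Z_{\mathbb R}$. So $i_x^!P'=0$ at level $b$ and $i_x^!P'\cong i_x^!P$ at level $a$. This proves (6.2).

*Upper bound.* Our group is the compactly supported cohomology of $A_k\setminus A_{k-1}$. This set is the union of the open simplices whose largest weight is $k$. Such a simplex has dimension $d\le k+\lceil e/2\rceil$. It contributes $i_x^*P'[-d]$, which lies in degrees at most $k$.

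*Lower bound.* Let $O_k$ be the union of the open stars of the vertices of $A_k$. The non-empty intersections of these stars are the open stars of simplices of $A_k$, since $A_k$ is full. Derived sections over such a star, or over its intersection with $A_k$, equal the stalk on that simplex. Hence $\mathbb H^*(O_k;P')\cong\mathbb H^*(A_k;P')$.

Our group is therefore the cohomology of $O_k$ with supports in $O_k\setminus O_{k-1}$. This set is the union of the open simplices whose smallest weight is $k$. Such a simplex has dimension $d\le\lfloor e/2\rfloor-k$. It contributes $i_x^!P'[d]$, which lies in degrees at least $k$. ∎

**Proof of Theorem A.** We first prove (2). For a subcomplex $S$ put $S_{(k)}=S\cap(A_k\cup B)$. For a vertex $v$ of weight $k$, let $E_v$ be its closed star in $A_k$.

No two vertices of weight $k$ are adjacent. So $S_{(k)}\setminus S_{(k-1)}$ is the disjoint union of the relatively closed sets $(S\cap E_v)\setminus S_{(k-1)}$. Exactness and excision show that restriction is an isomorphism
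$$\mathcal K^*(S_{(k)},S_{(k-1)})\cong\bigoplus_{v\text{ of weight }k}\mathcal K^*(S\cap E_v,\,S_{(k-1)}\cap E_v). \tag{6.3}$$
The same holds for $\mathbb H^*(\,\cdot\,;P)$. Applying (6.1) to each summand gives isomorphisms
$$\mathcal K^*(S_{(k)},S_{(k-1)})\cong\mathbb H^{*-n}(S_{(k)},S_{(k-1)};P). \tag{6.4}$$
They are natural in $S$, and they equal $\beta$ when $\operatorname{diam}S<d_0$.

For $S=A$, we claim that these isomorphisms commute with the connecting maps
$$\mathcal K^*(A_{(k-1)},A_{(k-2)})\to\mathcal K^{*+1}(A_{(k)},A_{(k-1)}).$$
By (6.3), this can be checked after restriction to each $S=E_v$. There it holds because $\beta$ commutes with connecting maps.

By Lemma 6.1, for $S=A$ both sides of (6.4) are concentrated in degree $k+n$. As in cellular cohomology, each theory on $(A,B)$ is then the cohomology of the complex formed by these groups and connecting maps. We have just identified the two complexes. With Lemma 5.2, this gives
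$$HF^*(D)\cong\mathcal K^*(A,B)\cong\mathbb H^{*-n}(A,B;P)$$
in $\operatorname{Ind}\mathcal G$. The outer terms lie in $\mathcal G$, so they are isomorphic for all small $\epsilon$. This proves (2).

Part (1) is the case $H=0$, $a=-1$, $b=1$.

In (3), the cone $\mathfrak C$ is semialgebraic. So $H(\Sigma(H))$ is a semialgebraic set of measure zero, hence finite. By Lemma 3.1, a window above this set contains no chords for small $\epsilon$. By (2), $\mathbb H^*(Z_H^{b'},Z_H^b;P)=0$ for generic large $b<b'$. Exhausting $Z$ by such sublevel sets gives
$$\mathbb H^*(Z,P)\cong\mathbb H^*(Z_H^b;P)$$
by [KS1, Proposition 2.7.1]. Now apply (2) with $a<\min_ZH$. Any two large values of $b$ give the same Floer complex for small $\epsilon$, so $b$ need not be generic. ∎

**Proof of Theorem C.** Choose a neighbourhood $N$ of $Z$ in which the parts of $Z$ with different critical values lie in different components. On $N$, let $f$ be $\operatorname{Re}w$ minus the real part of the corresponding critical value. Then $\Phi_f[n]\cong\mathcal{PV}_w$. As in the proof of Theorem A(3), all large levels of $\rho$ are regular.

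Consider the Morse data $(\rho+\chi,\,-1,\,b+\sigma)$. Here $\sigma>0$, and $\chi\ge0$ vanishes near $Z$ and makes $\rho+\chi$ proper on $N$. These data are cofinal for $(Z_\rho^b,\emptyset)$.

By (4.3), for small $\epsilon$ the lines being counted lie where $\chi=0$. So all these complexes equal the complex in the theorem, and the continuation maps are identities. By Lemma 4.1, its cohomology is $\mathbb H^{*-n}(Z_\rho^b;\mathcal{PV}_w)$. Since $\mathcal{PV}_w$ is algebraically constructible and $\rho$ is semialgebraic, this equals $\mathbb H^{*-n}(Z,\mathcal{PV}_w)$ for large $b$. ∎

## 7. Full Floer cohomology

Reduce the structure group of $TX$ from $Sp(2n,\mathbb C)$ to its maximal compact subgroup. This gives a metric $g$ and anticommuting orthogonal almost complex structures $\mathsf J,\mathsf K$ with
$$\Omega=g(\mathsf J\cdot,\cdot)+i\,g(\mathsf K\cdot,\cdot).$$
They need not be integrable. We call $X$ *geometrically bounded* if $g$ can be chosen complete, with bounded curvature and positive injectivity radius. The monotonicity lemma then confines connected curves of bounded energy that meet a given compact set. Perturbations below are compactly supported.

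Put $\Theta=\cos\theta\,\mathsf J+\sin\theta\,\mathsf K$. Then $\Omega(v,\Theta v)=e^{i\theta}|v|^2$, so $\Theta$ is $\omega$-tame for $|\theta|<\pi/2$. The next lemma is due to [SV] in the hyperkähler case.

**Lemma 7.1.** *For all but countably many $\theta$, every $\Theta$-holomorphic sphere, every $\Theta$-holomorphic disc on $L_0$ or $L_1$, and every finite energy $\Theta$-holomorphic map $\mathbb R\times[0,1]\to X$ with boundary on $L_0,L_1$ is constant.*

*Proof.* Such a curve has $\int u^*\Omega=e^{i\theta}\operatorname{Area}(u)$. So it suffices to show that these integrals lie in a countable set independent of $\theta$. This is clear for spheres and discs.

Lemma 2.1, applied to $\operatorname{Re}\Omega$ and $\operatorname{Im}\Omega$ with $K=Z$, gives a complex action $\mathcal A^{\mathbb C}$ on small paths. Consider smooth maps $v:[s_0,s_1]\times[0,1]\to X$ with boundary on $L_0,L_1$ and small end paths. The quantity
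$$\int v^*\Omega+\mathcal A^{\mathbb C}(v(s_1))-\mathcal A^{\mathbb C}(v(s_0))$$
is locally constant on the separable space of such maps. It therefore takes countably many values.

If $u$ has finite energy, then $du\to0$ uniformly as $s\to\pm\infty$, by the mean value inequality. So $u(s)$ is small for large $|s|$, and $\mathcal A^{\mathbb C}(u(s))\to0$. For long truncations of $u$, the quantity above is independent of the truncation and tends to $\int u^*\Omega$. So $\int u^*\Omega$ is one of the countably many values. ∎

Fix such a $\theta$ with $|\theta|<\pi/2$. Use generic Floer data $(G_t,J_t)$ with $J_t=\Theta$ at $t=0,1$. There are no disc bubbles. Since $c_1(X,\omega)=0$, sphere bubbles generically miss the moduli spaces of dimension at most one [HS].

Weight each strip by $T^{\text{energy}}$. This gives a finite free complex $C(G,J)$ over the valuation ring $\Lambda_0\subset\Lambda$. Its cohomology over $\Lambda$ is $HF^*(L_0,L_1;\Lambda)$.

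**Proof of Theorem B.** We use the stability of torsion exponents [FOOO, U]. For a finite free $\Lambda_0$-complex $C$, let $t(C)$ be the least $t\ge0$ such that $T^t$ kills the torsion of $H(C)$. If there are chain maps $C\rightleftarrows C'$ whose compositions are homotopic to $T^c$, then $t(C')\le t(C)+c$.

Continuation maps between $G$ and $G'$, each multiplied by $T^{\|G-G'\|_{C^0}}$, are defined over $\Lambda_0$. They have the stated property with $c=2\|G-G'\|_{C^0}$. Hence there is $t_0$ with
$$t(C(G,J))\le t_0\quad\text{whenever }\|G\|_{C^0}\le1.$$

Now take $(G,J)$ very close to $(0,\Theta)$. All chords are then small and have $|\mathcal A_G|\le1/2$. Moreover, every strip of energy at most $t_0+3$ is small. Otherwise Gromov compactness, applied to suitable translates, would produce a non-constant curve forbidden by Lemma 7.1.

Let $C'$ be the $\Lambda_0$-span of the rescaled generators $T^{\mathcal A_G(x)}x$. By (2.3), the energy of a small strip is the difference of the actions at its ends. So in this basis
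$$d=d_{\rm loc}+T^{t_0+2}d',$$
where $d_{\rm loc}$ is the local Floer differential over $\Bbbk$ and $d'$ has entries in $\Lambda_0$. Also
$$T^{1/2}C(G,J)\subset C'\subset T^{-1/2}C(G,J),$$
so $t(C')\le t_0+1$.

In each degree, the Smith normal form of $d$ on $C'$ has exactly $\operatorname{rank}d_{\rm loc}$ unit entries. All its other entries are divisible by $T^{t_0+2}$. A non-zero entry of this kind would force $t(C')\ge t_0+2$, so these entries vanish. Thus $d$ and $d_{\rm loc}$ have the same rank in each degree, and
$$HF^k(L_0,L_1;\Lambda)\cong HF^k_{\rm loc}(L_0,L_1;\Bbbk)\otimes_\Bbbk\Lambda .$$
Theorem A(1) and the universal coefficient theorem complete the proof. ∎
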